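\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ind}{ind}

\begin{document}
\title[Riemann type solutions]{Riemann type solutions of the Allen-Cahn equation in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study entire solutions of the Allen-Cahn equation
\[
-\Delta u=u-u^3\quad\text{in }\R^3
\]
which change sign under the translation by $(T,0,h)$ and have infinitely many horizontal planar ends, at distance $h$ from each other. For every $h>\pi$ and every $T$ between $0$ and an explicit threshold $T_*(h)$, we prove that there is a nontrivial solution of this kind, with Morse index one per period. There is none for $T=0$, and none of finite index for $T>T_*(h)$. As $h\to\infty$ with $T/h$ fixed, the rescaled nodal sets converge to one of Riemann's minimal surfaces. All of Riemann's surfaces arise in this way.
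\end{abstract}
\maketitle

\section{Introduction and statement of main results}

The Allen-Cahn equation
\begin{equation}\label{AC}
\Delta u=W'(u)\quad\text{in }\R^3,\qquad W(u)=\tfrac14(1-u^2)^2,
\end{equation}
is a basic model of phase transitions. Its entire solutions are tied both to minimal surfaces and to the Toda lattice. This paper concerns the solutions with infinitely many parallel planar ends.

For each $h>\pi$, the equation $g''=W'(g)$ has a unique solution $g_h$ which is positive on $(0,h)$ and vanishes at $0$ and $h$. It satisfies $g_h(z+h)=-g_h(z)$. Given $T\ge0$, put $P=(T,0,h)$, and let $r$ be the distance from $X=(x_1,x_2,x_3)$ to the line $\R P$. We say that a bounded solution $u\not\equiv g_h(x_3)$ of \eqref{AC} is of \emph{Riemann type} if
\begin{equation}\label{RT}
u(X+P)=-u(X),\qquad u(X)-g_h(x_3)\to0\ \text{ as }r\to\infty .
\end{equation}
Outside a cylinder, its nodal set consists of graphs asymptotic to the planes $x_3=nh$, $n\in\Z$. Stability and Morse index will always refer to variations which are antiperiodic as in \eqref{RT} and have compact support modulo $P$.

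Liu and Wei \cite{LW} proved the nondegeneracy of the traveling lump
\[
Q_n=\ln\frac{\frac14+(n-1+2\sqrt2x)^2+4y^2}{\frac14+(n+2\sqrt2x)^2+4y^2}
\]
of the Toda lattice $\frac14\Delta q_n=e^{q_{n-1}-q_n}-e^{q_n-q_{n+1}}$. They stated as a corollary that gluing produces singly periodic solutions of \eqref{AC} modeled on it. Gui, Liu, Wang and Yang \cite[Section 2]{GLWY} then described the picture to be expected: such solutions should depend on two parameters, with the Toda lump near one part of the boundary of the parameter space and Riemann's minimal surfaces near another. As far as we know, neither the solutions for general parameters nor those close to Riemann's surfaces have been constructed.

Much more is known when there are finitely many ends. We refer to \cite{DKW} for solutions built on nondegenerate minimal surfaces of finite total curvature, to \cite{ADW} for the Toda regime, to \cite{GLW} for a global family with two ends, and to \cite{LWWW} for the structure of solutions whose index in all of $\R^3$ is finite. Solutions modeled on the helicoid were found in \cite{DMP} by using its screw symmetry. No continuous symmetry is available for \eqref{RT}.

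There is also an analogy with the Gross-Pitaevskii equation. As $h\to\pi$, problem \eqref{RT} formally reduces to the equation for its planar traveling waves. These waves were obtained for almost every subsonic speed by Bellazzini and Ruiz \cite{BR}, and recently for every subsonic speed by Gui, Lai, Qin and Wei \cite{GLQW}. In our problem the role of the speed of sound is played by
\begin{equation}\label{Tstar}
T_*(h)=\Big(\frac{h\,\sigma(h)}{\sigma'(h)}\Big)^{1/2},\qquad \sigma(h)=\int_0^h g_h'(z)^2\,dz .
\end{equation}
The function $T_*$ increases from $0$ to $\infty$, at least exponentially fast for large $h$. Our first result covers the whole subsonic range.

\begin{theorem}\label{main}
Let $h>\pi$.

(i) For every $T\in(0,T_*(h))$, equation \eqref{AC} has a Riemann type solution $u$. It is even in $x_2$, has Morse index one, and satisfies
\[
|u-g_h(x_3)|\le C(1+r)^{-\alpha}
\]
for some $C,\alpha>0$.

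(ii) There is no Riemann type solution for $T=0$, and there is none of finite Morse index for $T>T_*(h)$.
\end{theorem}

Riemann's minimal surfaces are foliated by circles and lines in horizontal planes. For each $t>0$ there is, up to translation, exactly one whose translation group is generated by $(t,0,1)$; see Section \ref{last}. We denote it by $\mathcal R_t$.

\begin{theorem}\label{limit}
Fix $t>0$. For large $h$, let $u_h$ be the solution constructed in Theorem \ref{main} with $T=th$. After suitable translations, the sets $h^{-1}\{u_h=0\}$ converge to $\mathcal R_t$ as $h\to\infty$, locally in $C^1$ and with multiplicity one.
\end{theorem}

\begin{corollary}
Each of Riemann's minimal surfaces is the multiplicity one limit, as $\varepsilon\to0$, of the nodal sets of entire solutions of $-\varepsilon^2\Delta u=u-u^3$.
\end{corollary}

For large $h$, nearly flat interfaces $x_3=nh+q_n/\sqrt2$ formally obey $T_*^2\Delta q_n=e^{q_{n-1}-q_n}-e^{q_n-q_{n+1}}$. The lump $Q_n$ therefore corresponds to $h\to\infty$ with $T\approx T_*/\sqrt2$. Theorem \ref{main} includes these parameters, but we do not prove that our solutions converge to the lump there. Uniqueness and the case $T=T_*(h)$ are also left open.

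The idea of the proof is to regard $x_2$ as time. For $0<T<T_*$, the state $g_h$ is a local, but not a global, minimizer of the energy of a long periodic slice. We minimize the action of paths escaping from it, following the energy constrained method of Alessio and Montecchiari \cite{AM}. The difficulty is to bound the escape time independently of the length of the slice. As in \cite{BR,GLQW}, the bound comes from information on the second variation. We classify the stable antiperiodic solutions in the plane, by a nodal line argument inspired by \cite{HHOO}, and we show that stability controls a conserved flux in $L^2$. For Theorem \ref{limit}, we show that the limit interface has finite total curvature and index one in the quotient. A count in the spirit of Ros \cite{Ros} and Chodosh and Maximo \cite{CM} leaves the genera one and three. A parity argument excludes three, and the theorem of L\'opez, Ritor\'e and Wei \cite{LRW} identifies the surface.

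\section{Preliminaries on the periodic solutions}

Write $g=g_h$ and $a=\max g$. Since $g'^2=2W(g)-2W(a)$, we have
\[
h=2\int_0^1\frac{ds}{\sqrt{(1-s^2)(1-a^2(1+s^2)/2)}},\qquad
\sigma=\int_{-a}^a\sqrt{2W(s)-2W(a)}\,ds .
\]
Thus $h$ is a power series in $a^2$ with positive coefficients, and $h=O(1+|\ln(1-a)|)$. Moreover $\sigma'=-h\frac{d}{dh}W(a)$, so that $T_*^2=\frac{\sigma}{a(1-a^2)}\frac{dh}{da}$. This gives the properties of $T_*$ stated after \eqref{Tstar}.

We use $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and the norm of $L^2(0,h)$. Unless stated otherwise, functions of $z$ satisfy $f(z+h)=-f(z)$. Constants may depend on $T$ and $h$. We call a constant \emph{uniform} if it can be taken independent of $h$ when $T/h$ is fixed and $h$ is large. Let $\cL=-\partial_z^2+W''(g)$.

\begin{lemma}\label{hill}
(i) If $\phi\perp g'$, then $\langle\cL\phi,\phi\rangle\ge\kappa\|\phi\|_{H^1}^2$ with a uniform $\kappa>0$.

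(ii) Let $\lambda(\vartheta)$ be the lowest eigenvalue of $\cL$ under the condition $f(z+h)=-e^{i\vartheta}f(z)$. Then $\lambda(\vartheta)\ge-\vartheta^2/T_*^2$, and $\lambda(\vartheta)/\vartheta^2\to-1/T_*^2$ as $\vartheta\to0$.
\end{lemma}

\begin{proof}
Even antiperiodic functions vanish at $\pm h/2$. Among them $g'$ is the ground state, because it is positive on $(-h/2,h/2)$. Odd antiperiodic functions vanish at $0$ and $h$. On them $\cL$ is positive, because $(\cL-2g^2)g=0$ and $g>0$ on $(0,h)$. Hence the antiperiodic eigenvalues are $0=\lambda_1<\lambda_2\le\cdots$. As $h\to\infty$, $g$ converges locally to $\tanh(z/\sqrt2)$, and $W''(g)\ge1$ at distance at least $2$ from $h\Z$. The limit operator on $\R$ has $0$ as a simple isolated lowest eigenvalue. So $\lambda_2$ stays away from $0$, and (i) follows.

Let $\Delta_H(\lambda)$ be the Hill discriminant of $\cL$; see \cite{E}. At $\lambda=0$ the normalized solutions are $y_1=g'/g'(0)$ and $y_2=\partial_hg/\partial_hg'(0)$. They satisfy $y_1(h)=y_2'(h)=-1$ and $y_1'(h)=0$. Differentiating $g_h(h)=0$ gives $(\partial_hg)(h)=g'(0)$. Since $g'(0)^2=\frac12-2W(a)$, the standard formula for the derivative of the discriminant yields
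\[
\Delta_H'(0)=-y_2(h)\int_0^hy_1^2=-\frac{\sigma}{g'(0)\,\partial_hg'(0)}=-T_*^2 .
\]
The entire function $\Delta_H+2$ has order $1/2$, and its zeros are the $\lambda_k$. By Hadamard's theorem, $\lambda=\lambda(\vartheta)$ satisfies
\[
2-2\cos\vartheta=\Delta_H(\lambda)+2=-T_*^2\,\lambda\prod_{k\ge2}(1-\lambda/\lambda_k).
\]
The product is at least $1$ when $\lambda\le0$, and it tends to $1$ as $\vartheta\to0$. This proves (ii).
\end{proof}

Set $L=|P|$, $c=T/L$ and $\mu=h/L$. We introduce the coordinates
\[
x=cx_3-\mu x_1,\qquad y=x_2,\qquad z=x_3,
\]
and write $u=v(x,y,z)$. Then $r^2=x^2+y^2$, the function $v$ is antiperiodic in $z$, and \eqref{AC} becomes
\begin{equation}\label{eq}
D^2v+v_{yy}+\mu^2v_{zz}=W'(v),\qquad D=\partial_x+c\,\partial_z .
\end{equation}
If $s$ is defined by $z=cx+\mu s$, then $(x,y,s)$ are Euclidean coordinates, in which $P=(0,0,L)$. When we work with \eqref{eq}, $\nabla$ means $(\partial_x,\partial_y)$, and integrals in $z$ are taken over $(0,h)$. The second variation is
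\[
Q_v(f)=\int (Df)^2+f_y^2+\mu^2f_z^2+W''(v)f^2 .
\]
On a mode $e^{i\xi x}f(z)$, the form $Q_g$ equals
\[
\int_0^h\mu^2\xi^2|f|^2+|f'+ic\xi f|^2+W''(g)|f|^2 ,
\]
whose lowest eigenvalue is $\mu^2\xi^2+\lambda(\mu T\xi)$. By Lemma \ref{hill},
\begin{equation}\label{thr}
g\text{ is stable if and only if }T\le T_*(h).
\end{equation}
This holds with or without the variable $y$.

For the rest of this section, let $0\le T<T_*$. We define the \emph{flux} $j$ and the \emph{deviation} $d$ of $v$ by
\[
j(x,y)=\langle Dv,v_z\rangle,\qquad
d(x,y)=\min_b\|v(x,y,\cdot)-g(\cdot+b)\|_{H^1}+\|\nabla v(x,y,\cdot)\| .
\]
The flux of $g$ is $J=c\sigma$. For bounded entire solutions, $d$ is Lipschitz, with a constant independent of the solution.

The translates of $g$ form a smooth embedded circle in $L^2(0,h)$, parametrized by $\R/2h\Z$. Where $d$ is small, the nearest point projection gives a smooth phase $\theta(x,y)\in\R/2h\Z$ such that
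\begin{equation}\label{gauge}
v(x,y,z)=g(z+\theta)+\phi(x,y,z+\theta),\qquad \phi(x,y,\cdot)\perp g' .
\end{equation}
Let $Z=(\nabla\theta,\phi,\nabla\phi)$. We regard $Z$ as a point of the Hilbert space $\R^2\times H^1_\perp\times(L^2_\perp)^2$, where $\perp$ means orthogonality to $g'$. Differentiating the relation $\langle v,g'(\cdot+\theta)\rangle=0$, we find $C^{-1}d\le|Z|\le Cd$. Put $e_0=\int_0^h\frac12g'^2+W(g)$. The energy of $v$ over the point $(x,y)$ is then $e_0+J\theta_x+F(Z)$, where
\begin{align*}
F(p,\phi,\psi)={}&\int_0^h\Big[\tfrac12\big|\psi+(ce_1+p)(g'+\phi')\big|^2+\tfrac{\mu^2}2(g'+\phi')^2+W(g+\phi)\Big]dz\\
&-e_0-Jp_1 .
\end{align*}
This is a continuous polynomial. It satisfies $F(0)=0$ and $F'(0)=0$, and $F''(0)$ is the quadratic form
\[
q(p,\phi,\psi)=\sigma|p|^2+\|\psi\|^2+\langle\cL\phi,\phi\rangle+4cp_1\langle g',\phi'\rangle+2c\langle\psi_1,\phi'\rangle .
\]
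The width of the tubular neighborhood and the bounds on the coefficients of $F$ are uniform, since $g'$ decays exponentially away from $h\Z$.

\begin{lemma}\label{coer}
Let $I=\R$ or $I=\R/\ell\Z$. Let $p\in L^2(I)$, and let $\phi\in H^1(I\times(0,h))$ satisfy $\phi(x,\cdot)\perp g'$. Then $Z=(pe_1,\phi,\phi_xe_1)$ satisfies
\[
\int_Iq(Z)\,dx\ge\kappa\int_I|Z|^2dx ,
\]
where $\kappa>0$ is uniform and independent of $\ell$.
\end{lemma}

\begin{proof}
Fix $h$ and write $q=q^c$. Let $c_*$ be the value of $c$ corresponding to $T_*$. If $p=\theta_x$, integration by parts gives $\int q^c(Z)=Q_g(\theta g'+\phi)$. By \eqref{thr}, $q^{c_*}$ is nonnegative on every Fourier mode with $\xi\ne0$. By continuity in $\xi$, the same holds for $\xi=0$. Now
\[
q^c=(1-c/c_*)\,q^0+(c/c_*)\,q^{c_*},
\]
and $q^0$ is coercive by Lemma \ref{hill}. Uniformity follows because $c_*\to1$ as $h\to\infty$.
\end{proof}

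We now fix a sufficiently small uniform constant $\delta>0$. For a function $f(x,z)$ which is $\ell$-periodic in $x$, set
\[
V(f)=\int_0^\ell\!\!\int_0^h\Big[\tfrac12(Df)^2+\tfrac{\mu^2}2f_z^2+W(f)\Big]dz\,dx-\ell e_0 .
\]
We denote by $|\cdot|_\ell$ the $L^2$ norm over one period, for functions of $(x,z)$ or of $x$ alone. Suppose that $f$ has the form \eqref{gauge}. Let $Z^x=(\theta_xe_1,\phi,\phi_xe_1)$, and let $m\in\Z$ be the degree of $\theta$. Then
\begin{equation}\label{VF}
V(f)=2hJm+\int_0^\ell F(Z^x)\,dx .
\end{equation}

\begin{lemma}\label{slice}
Let $v$ be a solution of \eqref{eq} which is $\ell$-periodic in $x$. Suppose that $d\le\delta$ on the slice at height $y$, and let $n(y)=\int_0^\ell|Z^x|^2dx$. Then on this slice
\begin{gather}
C^{-1}n\le V(v)-2hJm\le Cn,\qquad |j-J|_\ell^2\le Cn,\label{s1}\\
n\le C\big(|j-J|_\ell^2+|v_{yy}|_\ell^2\big),\label{s2}
\end{gather}
where $C$ is uniform and independent of $\ell$.
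\end{lemma}

\begin{proof}
We have $F=\frac12q+O(|Z|^3)$ and $\partial_{p_1}F(Z^x)=j-J$. Hence \eqref{s1} follows from \eqref{VF} and Lemma \ref{coer}. In the same way, $\int F'(Z^x)Z^x\,dx\ge C^{-1}n$. The $L^2$ gradient of $V$ at the slice is $v_{yy}$, so
\[
\int_0^\ell F'(Z^x)Z^x\,dx=\int_0^\ell\Big[(j-J)\theta_x+\langle v_{yy},\phi(x,y,\cdot+\theta)\rangle\Big]dx .
\]
The Cauchy-Schwarz inequality gives \eqref{s2}.
\end{proof}

\begin{lemma}\label{decay}
Let $v$ be a bounded entire solution of \eqref{eq}. If $d\in L^2(\R^2)$, then $|v-g(z+b)|\le C(1+r)^{-\alpha}$ for some $b$ and some $\alpha>0$. Conversely, if $v-g\to0$ as $r\to\infty$, then $d\in L^2(\R^2)$.
\end{lemma}

\begin{proof}
In both cases $d\to0$ at infinity, and $\theta$ has a real valued lift outside a disc. In the first case this is because $\nabla\theta\in L^2$. In the second, $\theta\to0$ modulo $2h$.

Let $\eta(x,y)$ be a cutoff function supported outside this disc, and let $b\in\R$. Put $Z_\eta=((\theta-b)\nabla\eta,0,\phi\nabla\eta)$. Varying $(\theta,\phi)$ in the direction $\eta^2(\theta-b,\phi)$, we get
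\[
0=\int F'(Z)(\eta^2Z+2\eta Z_\eta)=\int q(\eta Z+Z_\eta)-q(Z_\eta)+O\big(\delta\eta^2|Z|^2+\delta|Z_\eta|^2\big).
\]
Here $\eta Z+Z_\eta$ is the vector associated with the pair $(\eta(\theta-b),\eta\phi)$. We apply Lemma \ref{coer} to it for each $y$. Since the $y$ derivatives enter $q$ only through $\sigma p_2^2+\|\psi_2\|^2$, we obtain
\begin{equation}\label{cacc}
\int\eta^2|Z|^2\le C\int|\nabla\eta|^2\big(|\theta-b|^2+\|\phi\|^2\big).
\end{equation}
If $\theta$ is bounded, the right side stays bounded as the support of $\eta$ expands. This proves the converse statement.

Now assume $d\in L^2$, and let $I(R)=\int_{r>R}|Z|^2$. By Hardy's inequality, $\theta/(r\ln r)$ is square integrable near infinity. With a logarithmic cutoff, \eqref{cacc} therefore extends to a function $\eta$ which vanishes for $r<R$ and equals $1$ for $r>2R$. Take for $b$ the mean of $\theta$ on the annulus $R<r<2R$. The Poincar\'e inequality gives $I(2R)\le C(I(R)-I(2R))$. Hence $I(R)\le CR^{-2\beta}$ for some $\beta>0$. Since $d$ is Lipschitz, it decays like a power of $r$. Since $\nabla\theta$ is bounded, Morrey's inequality with exponent $2+\beta$ bounds the oscillation of $\theta$ on the annulus by $CR^{-\beta/(2+\beta)}$. We conclude by summing over dyadic annuli.
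\end{proof}

\section{The stable antiperiodic solutions}

In this section we draw two consequences from stability. The first is a classification in the plane, for which we use the Euclidean coordinates $(x,s)$ and the gradient in these variables.

\begin{proposition}\label{class}
Let $L>\pi$. Let $u(x,s)$ be a bounded solution of $\Delta u=W'(u)$ in $\R^2$ with $u(x,s+L)=-u(x,s)$, and suppose that it is stable under antiperiodic variations. Then
\begin{equation}\label{oneD}
u=g_{h'}(c'x+\mu's+b),\qquad \mu'=h'/L,\quad c'^2+\mu'^2=1,\quad |c'|L\le T_*(h').
\end{equation}
Moreover, $h'$ and $c'$ are determined by the flux $\int_0^Lu_xu_s\,ds$.
\end{proposition}

We work on the cylinder $\mathcal C=\R\times\R/2L\Z$, and we call the translation by $(0,L)$ the half turn.

\begin{lemma}\label{nodal}
Let $u$ be as in Proposition \ref{class}, and let $w=\partial_eu\not\equiv0$ be a directional derivative. Then the sets $\{w>0\}$ and $\{w<0\}$ are connected in $\mathcal C$, and every loop contained in one of them is contractible in $\mathcal C$. Moreover $\nabla w\ne0$ on $\{w=0\}$.
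\end{lemma}

\begin{proof}
Let $\Omega$ be a component of $\{w\neq0\}$ in $\R\times\R/L\Z$. For cutoff functions $\eta_R(x)=\eta(x/R)$ we have
\[
Q_u(\eta_Rw1_\Omega)=\int_\Omega\eta_R'^2w^2\to0\quad\text{as }R\to\infty .
\]
By the Cauchy-Schwarz inequality for the nonnegative form $Q_u$, the function $w1_\Omega$ solves the linearized equation. By unique continuation it equals $w$. So $\{w\ne0\}$ is connected in $\R\times\R/L\Z$. Each of the sets $\{\pm w>0\}\subset\mathcal C$ projects homeomorphically onto it.

If $\{w>0\}$ contained a noncontractible loop, it would contain a simple one. The half turn of this loop lies in $\{w<0\}$, so the two loops are disjoint. One of them then separates the other from $x=+\infty$. This is impossible, because $x$ has the same maximum on both.

Suppose finally that $w$ and $\nabla w$ vanish at $X_0$. By the local structure of nodal sets in the plane, at least four sectors of alternating sign meet at $X_0$. Join two positive sectors inside $\{w>0\}$. This gives a Jordan curve through $X_0$ in the planar surface $\mathcal C$. It separates two negative sectors, which contradicts the connectedness of $\{w<0\}$.
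\end{proof}

\begin{lemma}\label{nocrit}
If $u$ is as in Proposition \ref{class} and is not one dimensional, then $H=W(u)-\frac12|\nabla u|^2$ has no critical point.
\end{lemma}

\begin{proof}
Lemma \ref{nodal} applies to every $w_e=\partial_eu$. We first show that $\nabla u$ never vanishes. Suppose $\nabla u(X_0)=0$. For each unit vector $e$, the points $X_0$ and $X_1=X_0+(0,L)$ are then regular zeros of $w_e$. Join $X_0$ to $X_1$ in $\mathcal C$ by a path whose interior lies in $\{w_e>0\}$ and which is transversal to the nodal line at both ends. Along this path $s$ increases by $n(e)L$, where $n(e)$ is odd. By Lemma \ref{nodal}, $n(e)$ does not depend on the path. The same path serves for all nearby directions, so $n$ is constant on the unit circle. On the other hand, the half turn of the path, run backwards, is admissible for $-e$. Hence $n(-e)=-n(e)$, a contradiction.

The equation gives $H_x=u_xu_{ss}-u_su_{xs}$ and $H_s=u_su_{xx}-u_xu_{xs}$. At any point $X_0$, choose $e=(-u_s,u_x)(X_0)\neq0$. Then $w_e(X_0)=0$ and $\nabla w_e(X_0)=(-H_s,H_x)(X_0)$. This vector is nonzero by Lemma \ref{nodal}.
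\end{proof}

\begin{proof}[Proof of Proposition \ref{class}]
Suppose first that $u$ is one dimensional. It is not zero, since $0$ is unstable for $L>\pi$. Thus $u=g_{h'}(c'x+\mu's+b)$, where $\mu'L$ is a positive odd multiple of $h'$. Lemma \ref{nodal}, applied to $u_s$, shows that $\mu'L=h'$. Now \eqref{thr} gives \eqref{oneD}.

The flux of this solution is $c'\sigma(h')$. Since $T_*$ is increasing, the admissible values of $h'$ form an interval, defined by $h'\le L$ and $h'^2+T_*(h')^2\ge L^2$. In its interior,
\[
\frac{d}{dh}\Big[\Big(1-\frac{h^2}{L^2}\Big)\sigma^2\Big]=\frac{2\sigma\sigma'}{L^2}\big(L^2-h^2-T_*^2\big)<0 .
\]
So the flux determines $h'$, and then $c'$.

For a general $u$, the equation shows that the flux is independent of $x$. Translate $u$ along a sequence on which $H$ tends to its supremum. A limit is a stable solution with the same flux, for which $H$ has a critical point. By Lemma \ref{nocrit} it is one dimensional. Hence $\sup H=W(\max g_{h'})$, where $h'$ is determined by the flux. The same argument applies to $\inf H$. Therefore $H$ is constant, and Lemma \ref{nocrit} shows that $u$ is one dimensional.
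\end{proof}

The second consequence of stability is an estimate for the flux which does not depend on the scale.

\begin{lemma}\label{flux}
Let $v$ be a bounded entire solution of \eqref{eq}. Let $S$ be a square in the $(x,y)$ plane, and let $S'$ be the concentric square of twice the size. If $v$ is stable over $S'$, then
\[
\|j-j_S\|_{L^2(S)}\le C\|v_y\|_{L^2(S'\times(0,h))},
\]
where $j_S$ is the mean of $j$ on $S$, and $C$ is independent of $v$ and $S$.
\end{lemma}

\begin{proof}
Denote the norm on the right by $\Lambda$, and let $k=\langle v_y,v_z\rangle$. Then $\|k\|_{L^2(S)}\le C\Lambda$. Integration by parts in $z$, together with \eqref{eq}, gives
\[
j_x+k_y=0,\qquad j_y+k_x=2\langle Dv_y,v_z\rangle .
\]
Assume that $S$ is centered at the origin. Choose $\eta(x,y)$ supported in $S'$, with $\eta=x$ on $S$ and $|\nabla\eta|\le C$. Let $\chi\in C_c^\infty(S)$. Since $v_y$ and $v_z$ solve the linearized equation,
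\begin{gather*}
Q_v(\eta v_y)=\int|\nabla\eta|^2v_y^2,\qquad Q_v(\chi v_z)=\int|\nabla\chi|^2v_z^2,\\
Q_v(\eta v_y,\chi v_z)=-2\int\chi v_zDv_y=-\int_S\chi\,(j_y+k_x).
\end{gather*}
The Cauchy-Schwarz inequality for $Q_v$ bounds the last integral by $C\Lambda\|\nabla\chi\|_{L^2}$. It follows that
\[
\Big|\int_Sj\chi_x\Big|+\Big|\int_Sj\chi_y\Big|\le C\Lambda\|\nabla\chi\|_{L^2}.
\]
Finally, $j-j_S$ is the divergence of a vector field in $H_0^1(S)$ whose gradient is bounded in $L^2$ by $C\|j-j_S\|_{L^2(S)}$, with a scale invariant constant. We take for $\chi$ the two components of this field.
\end{proof}

\section{The minimization problem on a cylinder}

Throughout this section $0<T<T_*$, and all functions are $\ell$-periodic in $x$. Our goal is the following result.

\begin{proposition}\label{cyl}
For every large $\ell$, equation \eqref{eq} has a solution $v$ with $|v|\le1$ and with the following properties.

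(a) We have $d\le\delta$ for $y\le0$, and $d(0,0)=\delta$. Over one period,
\begin{equation}\label{bounds}
\int v_y^2+\int_{y<0}d^2\,dx\,dy\le Ch^2,
\end{equation}
where $C$ is uniform and independent of $\ell$.

(b) For some $Y>0$, $v$ is even about $y=Y$ and stable in $\{y<Y\}$. Its Morse index is at most one.

(c) The number $Y$ stays bounded as $\ell\to\infty$.
\end{proposition}

We regard $V$ as a function on $L^2$, equal to $+\infty$ outside $H^1$. It is lower semicontinuous and has compact sublevel sets. Distances will be measured with $|\cdot|_\ell$. Let
\[
\cG=\{g(\cdot+b):b\in\R\},\qquad \cB=\{V\le0\}\setminus\cG .
\]
If $\psi(x,z)$ is orthogonal to $g'$ in $L^2$, Lemma \ref{coer} and the Poincar\'e inequality give $Q_g(\psi)\ge\kappa_\ell\|\psi\|_{H^1}^2$. Also
\[
V(g+\psi)\ge\tfrac12Q_g(\psi)+\int g\psi^3\ge\tfrac12Q_g(\psi)-C_\ell|\psi|_\ell\|\psi\|^2_{H^1}.
\]
Hence there is $r_\ell>0$ such that $V(f)>0$ whenever $0<\dist(f,\cG)\le3r_\ell$. In particular $\cB$ is compact.

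We call a path $\gamma\in H^1_{loc}(\R;L^2)$ admissible if it approaches $\cG$ as $y\to-\infty$ and approaches $\cB$ as $y\to+\infty$. Its action is
\[
\cA(\gamma)=\int_\R\Big[\tfrac12|\gamma'|_\ell^2+V_+(\gamma)\Big]dy,\qquad V_+=\max(V,0).
\]
For $\ell>2h/c$, define $f_0=g(z-\min(cx,2h))$ on $0\le x\le\ell$. A direct computation gives $V(f_0)=-c\sigma h$, so $f_0\in\cB$. The function $f_0-g$ is supported in a set of area $2h^2/c$. Running through the segment from $g$ to $f_0$ in unit time, we get
\begin{equation}\label{upper}
\inf\cA\le Ch^2/c
\end{equation}
with an absolute constant $C$.

Since $W''\ge-1$, we have $V((1-s)f+sf_1)\le(1-s)V_+(f)+\frac18|f-f_1|_\ell^2$ for $f_1\in\cB$ and $0\le s\le1$. With a suitable parametrization, the segment from $f$ to $f_1$ therefore has action at most
\begin{equation}\label{seg}
|f-f_1|_\ell\Big(\tfrac23\sqrt{2V_+(f)}+\tfrac12|f-f_1|_\ell\Big).
\end{equation}

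\begin{lemma}
The action has an admissible minimizer $\gamma$ with values in $[-1,1]$.
\end{lemma}

\begin{proof}
Outside any neighborhood of $\cG\cup\cB$, the function $V_+$ has a positive lower bound. So a path of finite action approaches $\cG$ or $\cB$ at each end. For the same reason, passing from distance $r_\ell$ to distance $2r_\ell$ from $\cG$ costs at least some $\kappa_1>0$.

Take a minimizing sequence $\gamma_n$. Truncation at $\pm1$ does not increase the action, fixes $\cG$, and maps $\cB$ into itself. We may thus assume $|\gamma_n|\le1$. Translate $\gamma_n$ so that $y=0$ is the last time at which $\dist(\gamma_n,\cG)=r_\ell$. The paths are equicontinuous, and $V$ has compact sublevel sets. Hence a subsequence converges locally uniformly to a path $\gamma$ with $\cA(\gamma)\le\inf\cA$. By the normalization, $\gamma$ approaches $\cB$ at $+\infty$.

Suppose that it also approaches $\cB$ at $-\infty$. Given $\varepsilon>0$, Fatou's lemma provides $y_0<0$ such that $\dist(\gamma_n(y_0),\cB)<\varepsilon$ and $V(\gamma_n(y_0))\le1$ along a subsequence. Replace $\gamma_n$ after time $y_0$ by a segment ending in $\cB$. By \eqref{seg}, the action drops by at least $\kappa_1-C\varepsilon$. This is impossible for small $\varepsilon$.
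\end{proof}

Let $Y\le+\infty$ be the first time at which $\gamma\in\cB$. For $y<Y$, put $v(\cdot,y,\cdot)=\gamma(y)$. A small variation supported in $\{y<Y\}$ stays outside $\cB$, where $V_+=V$. Hence $v$ is a stable solution of \eqref{eq} in $\{y<Y\}$. Reparametrizing the path, we also find
\begin{equation}\label{ham}
\tfrac12|v_y|_\ell^2=V(v)\quad\text{for }y<Y .
\end{equation}

\begin{lemma}\label{reflect}
If $Y<\infty$, the even extension of $v$ about $y=Y$ solves \eqref{eq} and has Morse index at most one.
\end{lemma}

\begin{proof}
Let $\omega(y)=|\gamma'(y)|_\ell$, and suppose that $\liminf_{y\to Y}\omega>0$. For $y_1$ close to $Y$, let $\omega_1=\inf_{[y_1,Y)}\omega$. Choose $y_0\in[y_1,Y)$ with $\omega(y_0)\le\frac54\omega_1$, and put $l=\int_{y_0}^Y\omega$. By minimality, \eqref{ham} and \eqref{seg},
\[
\omega_1l\le\int_{y_0}^Y\omega^2\le l\big(\tfrac56\omega_1+\tfrac12l\big).
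\]
Thus $\omega_1\le3l$. But $l\to0$ as $y_1\to Y$, a contradiction. So $\omega\to0$ along a sequence tending to $Y$. This gives the weak Neumann condition at $y=Y$, and the even extension is a smooth solution.

Even and odd variations are orthogonal for $Q_v$, and $Q_v\ge0$ on the odd ones by stability. It remains to prove $Q_v(f)\geq0$ for smooth even $f$ such that $f(Y)$ is orthogonal to $v_{yy}(Y)$. By unique continuation for $v_y$, we have $v_{yy}(Y)\not\equiv0$. Hence \eqref{ham} gives $V(\gamma(y))\ge\kappa(Y-y)^2$ near $Y$. Also $v_{yy}(Y)$ is the gradient of $V$ at $\gamma(Y)$. We can therefore choose a smooth compactly supported $f_1$ so that $\gamma_\varepsilon=\gamma+\varepsilon f+\varepsilon^2f_1$ satisfies $V(\gamma_\varepsilon(Y))<0$ for small $\varepsilon>0$. Stopped at time $Y$, this path is admissible. Moreover
\[
V(\gamma_\varepsilon(y))=V(\gamma(y))+O\big(\varepsilon|Y-y|+\varepsilon^2\big).
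\]
The negative part of $V(\gamma_\varepsilon)$ is thus $O(\varepsilon^2)$, and it is supported where $|Y-y|\le C\varepsilon$. It follows that $0\le\cA(\gamma_\varepsilon)-\cA(\gamma)=\frac14\varepsilon^2Q_v(f)+O(\varepsilon^3)$.
\end{proof}

Whether $Y$ is finite or not, $v$ is now an entire solution with $\int v_y^2\le2\cA(\gamma)$. The linearized equation gives
\begin{equation}\label{H1}
\|v_y\|_{H^1}^2\le C\cA(\gamma).
\end{equation}

\begin{lemma}\label{exit}
After a translation in $x$ and $y$, Proposition \ref{cyl}(a) holds and $Y>0$. Moreover $\int_{-\infty}^0|j-J|_\ell^2\,dy\le C$, and the action of $\gamma$ on $(-1,0)$ is at least $\kappa_2>0$. Both constants are independent of $\ell$.
\end{lemma}

\begin{proof}
By elliptic estimates, $\max_xd\to0$ as $y\to-\infty$. So the degree $m$ is zero on all sufficiently low slices. Let $y_0$ be the largest height, possibly infinite, below which $d\le\delta$. Below $y_0$ the degree remains zero, so $n\le CV$ by \eqref{s1}. There is a sequence $y_k\to Y$ along which $V(\gamma(y_k))\to0$. If $y_0\ge Y$, then $n(y_k)\to0$, and $\gamma(y_k)$ approaches $\cG$ instead of $\cB$. Hence $y_0<Y$. We translate so that $y_0=0$ and $d(0,0)=\delta$.

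For $y<0$, \eqref{s1} gives
\[
|d|_\ell^2+|j-J|_\ell^2\le C\big(V(v)+|v_y|_\ell^2\big).
\]
The upper bounds now follow from \eqref{upper}. The lower bound follows because $d$ is Lipschitz and $d(0,0)=\delta$.
\end{proof}

To bound $Y$, we consider
\[
\Gamma(y)=|v_y|_\ell^2+|v_{yy}|_\ell^2+|j-J|_\ell^2 .
\]

\begin{lemma}\label{return}
There is $R_0$ with the following property. If $\ell\ge R_0$, $y\le Y-R_0$ and $\Gamma(y)\le1/R_0$, then on the slice at height $y$ we have $d\le\delta$, $m=0$ and $n(y)\le C\Gamma(y)$.
\end{lemma}

\begin{proof}
Suppose that the inequality $d\le\delta$ fails along a sequence with $R_0\to\infty$. Translate the offending points to the origin and pass to the limit. We get a stable entire solution $\bar v$ with $d(0,0)\ge\delta$, such that $\bar v_y=\bar v_{yy}=0$ and $j=J$ on $\{y=0\}$. By unique continuation, $\bar v$ is independent of $y$. Using wide cutoff functions in $y$, we see that it is stable as a solution in the plane. In the coordinates $(x,s)$, $j$ is the flux of Proposition \ref{class}. Since $g$ is also stable and has flux $J$, that proposition shows that $\bar v$ is a translate of $g$. Then $d\equiv0$, a contradiction.

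Now \eqref{s2} gives $n\le C\Gamma$. By \eqref{s1} and \eqref{ham}, $2hJ|m|\le C\Gamma$. Since $J>0$, we have $m=0$ if $R_0$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cyl}]
By Lemmas \ref{reflect} and \ref{exit}, only (c) remains. Suppose that $Y\to\infty$ along a sequence $\ell\to\infty$, where the value $Y=\infty$ is allowed.

Fix $R$. For large $\ell$, cover one period of the strip $|y|<R$ by squares $S_i$ of side $2R$ centered on $y=0$, so that the doubled squares $S_i'$ have bounded overlap. Lemma \ref{flux} applies to each of them. Estimating $j_{S_i}-J$ on the lower half of $S_i$, we get
\[
\|j-J\|_{L^2(S_i)}\le C\|v_y\|_{L^2(S_i'\times(0,h))}+C\|j-J\|_{L^2(S_i\cap\{y<0\})} .
\]
We square and sum, and use \eqref{H1} and Lemma \ref{exit}. The result is
\[
\limsup_{\ell\to\infty}\int_{-R}^R\Gamma\,dy\le C,
\]
with $C$ independent of $R$. Along a subsequence, $\Gamma\,dy$ therefore converges locally weakly to a finite measure on $\R$.

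Let $\varepsilon>0$ be small. Choose $R_1\ge1$ so that this measure gives mass less than $\varepsilon$ to $\{|y|\ge R_1\}$, and set $R=R_1/\varepsilon$. For large $\ell$ we have $\int_{R_1\le|y|\le R}\Gamma\le\varepsilon$. Hence there are heights $y_\pm$ with $R/2<\pm y_\pm<R$ and $\Gamma(y_\pm)\le2\varepsilon/R$. By Lemma \ref{return}, these two slices have decompositions $(\theta_\pm,\phi_\pm)$ of degree zero, and $n(y_\pm)\le C\varepsilon/R$. Furthermore,
\[
|\gamma(y_+)-\gamma(y_-)|_\ell\le\int_{-R}^R|v_y|_\ell\,dy\le C\sqrt{R_1}+\sqrt{2R\varepsilon}\le C\sqrt{\varepsilon R}.
\]
The function $\zeta(x)=\dist(\theta_+-\theta_-,2h\Z)$ thus satisfies $|\zeta|_\ell^2\le C\varepsilon R$ and $|\zeta'|_\ell^2\le C\varepsilon/R$. For $\ell\ge R$ this gives $\sup\zeta^2\le C\varepsilon$. We can therefore choose real periodic lifts with $|\theta_+-\theta_-|=\zeta$.

On $(y_-,y_+)$, replace $\gamma$ by the path obtained from \eqref{gauge} by interpolating linearly between $(\theta_-,\phi_-)$ and $(\theta_+,\phi_+)$. By \eqref{VF}, the action of the new piece is at most
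\[
\frac CR\big(|\zeta|_\ell^2+|\phi_+-\phi_-|_\ell^2\big)+CR\big(n(y_+)+n(y_-)\big)\le C\varepsilon .
\]
The old piece has action at least $\kappa_2$ by Lemma \ref{exit}. For small $\varepsilon$ this contradicts minimality.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pf1}

\begin{proof}[Proof of Theorem \ref{main}]
(i) Let $\ell\to\infty$ in Proposition \ref{cyl}. Along a subsequence, the numbers $Y$ converge and the solutions converge locally smoothly. The limit $v$ is even about $y=Y$, is stable in $\{y<Y\}$, and has Morse index at most one. It satisfies Proposition \ref{cyl}(a), with integrals over all $x\in\R$, and $v_y\in H^1$ by \eqref{H1}.

By \eqref{bounds} and the symmetry, $d$ is square integrable outside the strip $0<y<2Y$. Since $v_y\in H^1$, we have $\partial_yd\in L^2(\R^2)$. Hence $d\in L^2(\R^2)$. Lemma \ref{decay} gives the decay estimate, after a translation in $z$. Since $d(0,0)=\delta$, the solution is not a translate of $g$. In particular $v_y\not\equiv0$.

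The function $v_y1_{\{y<Y\}}$ belongs to $H^1$, and $Q_v$ vanishes on it. If $v$ were stable, this function would solve the linearized equation, contrary to unique continuation. So the index is exactly one. A translation in $y$ makes $v$ even.

(ii) Let $T>T_*$. By \eqref{thr}, $Q_g(f)<0$ for some $f$ with compact support. For a Riemann type solution $v$, the form $Q_v$ is then negative on all distant translates of $f$. Hence the index is infinite.

Let $T=0$, and let $v$ satisfy \eqref{eq} and \eqref{RT}. Put
\[
U(x,y)=\int_0^h\big[\tfrac12v_z^2+W(v)\big]dz-e_0 .
\]
We claim that $U\ge0$, with equality only where $v(x,y,\cdot)$ is a translate of $g$. Indeed, a minimizer $f$ of this one dimensional energy is nonzero, because $h>\pi$. It has a zero, say at $0$. Replacing $f$ by $|f|$ on $(0,h)$ gives another minimizer. So $f$ has no zero in $(0,h)$, and $f=\pm g$.

By Lemma \ref{decay}, $d\in L^2$. The $2\times2$ tensor
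\[
\langle\partial_iv,\partial_kv\rangle-\delta_{ik}\big(\tfrac12\|\nabla v\|^2+U\big)
\]
is therefore integrable on $\R^2$. It is divergence free, so its integral vanishes. Its trace is $-2U$. Hence $U\equiv0$ and $v=g(z+\theta(x,y))$. The equation becomes $g'\Delta\theta+g''|\nabla\theta|^2=0$. Thus $\theta$ is constant, and $v=g$.
\end{proof}

\section{The Gauss maps of index one}

Let $\Sigma$ be a compact Riemann surface of genus $p\ge1$. Let $\nu:\Sigma\to\mathbb S^2$ be a holomorphic map of degree $p+1$, and let $\tau$ be an antiholomorphic involution with $\nu\circ\tau=-\nu$. We consider the conformally invariant form
\[
\cQ(f)=\int_\Sigma|\nabla f|^2-|\nabla\nu|^2f^2
\]
on functions with $f\circ\tau=-f$. Eigenfunctions are taken with respect to a smooth conformal metric which is invariant under the involutions considered.

\begin{proposition}\label{gauss}
We have $\ind\cQ\ge1$. Suppose that $\ind\cQ=1$, and that $\Sigma$ has an antiholomorphic involution $\rho$, commuting with $\tau$, such that

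(a) $\nu\circ\rho=(\nu_1,-\nu_2,\nu_3)$;

(b) $\rho$ has fixed points, and $\tau\rho$ has none;

(c) $\cQ\ge0$ on the functions which are odd under $\rho$.

\noindent Then $p=1$.
\end{proposition}

We regard sections of $\nu^*T\mathbb S^2$ as maps into $\R^3$. The next lemma is a variant of the harmonic form argument of \cite{Ros,CM}.

\begin{lemma}\label{ros}
Let $\xi$ be a holomorphic section of $\nu^*T\mathbb S^2$ with $\xi\circ\tau=-\xi$. If its three components are orthogonal to the negative eigenfunctions of $\cQ$, then $\xi=e\times\nu$ for some $e\in\R^3$. Consequently $p\le3\ind\cQ$.
\end{lemma}

\begin{proof}
Locally, $\xi$ is the derivative at $t=0$ of a family of holomorphic maps $\nu_t$. Differentiating $\Delta\nu_t+|\nabla\nu_t|^2\nu_t=0$, we obtain
\[
\Delta\xi+|\nabla\nu|^2\xi=-\big(\partial_t|\nabla\nu_t|^2\big)\big|_{t=0}\,\nu .
\]
Since $\xi\perp\nu$, it follows that $\sum_i\cQ(\xi_i)=0$. Under the orthogonality assumption each term is nonnegative, so each $\xi_i$ lies in the kernel of $\cQ$. Hence $\partial_t|\nabla\nu_t|^2=0$ at $t=0$. Near a regular point of $\nu$, the section $\xi$ is thus the pullback of a conformal vector field which preserves area. Such a field is an infinitesimal rotation. By analytic continuation, $\xi=e\times\nu$ everywhere.

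The bundle has degree $2p+2$. By the Riemann-Roch theorem, its holomorphic sections form a complex space of dimension $p+3$. The map $\xi\mapsto-\xi\circ\tau$ is an antilinear involution of this space, so its fixed set has real dimension $p+3$. Therefore $p+3-3\ind\cQ\le3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gauss}]
The first assertion follows from Lemma \ref{ros}. Under the further assumptions $p\le3$, and $p$ is odd because the holomorphic involution $\tau\rho$ has no fixed point. Suppose $p=3$. Let $f_1$ be the negative eigenfunction. By (c), it is even under $\rho$.

Stereographic projection from the $x_2$ axis turns $\nu$ into a meromorphic function $G$ of degree $4$, with $G\circ\rho=1/\bar G$ and $G\circ\tau\rho=-G$. We shall use all functions of this kind as test maps, as in Hersch's balancing argument.

\emph{Step 1. The family of test maps.} The surface $\Sigma'=\Sigma/\tau\rho$ has genus two. The zeros of $G$ descend to a divisor $E_0$ of degree two on $\Sigma'$, and the poles descend to $\rho E_0$. Put $\eta=E_0-\rho E_0$. Then $2\eta$ is the divisor of $G^2$. But $\eta$ is not principal, since $G$ does not descend to $\Sigma'$.

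Let $\cT$ be the set of effective divisors $E$ of degree two with $E-\rho E\sim\eta$. This condition says that the class of $E-E_0$ is fixed by $\rho$. The fixed classes form a compact real two dimensional subgroup of the Jacobian. Canonical divisors do not belong to $\cT$, because $\eta\not\sim0$. Away from them, the Abel map in degree two is an isomorphism. Hence $\cT$ is a closed surface, possibly disconnected, and $\rho$ acts freely on it.

For $E\in\cT$, choose a meromorphic function $k$ on $\Sigma'$ with divisor $E-\rho E-\eta$, and set $\Phi=kG$. The function $\Phi\cdot\overline{\Phi\circ\rho}$ is constant. It is positive, as we see on the fixed curve of $\rho$. We can thus arrange that $\Phi\circ\rho=1/\bar\Phi$, and this determines $\Phi$ up to a factor of modulus one. The pairs $(E,\Phi)$ form a circle bundle $\cP$ over $\cT$. The maps
\[
(E,\Phi)\mapsto(E,e^{i\alpha}\Phi),\qquad (E,\Phi)\mapsto(\rho E,1/\Phi)
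\]
generate a free action of $O(2)$ on $\cP$. Let $O(2)$ act on $\mathbb C$ by rotations and conjugation. Equivariant maps $\cP\to\mathbb C$ are then the sections of a plane bundle over the closed surface $\cT/\rho$. We compute its Euler number modulo two in two ways.

\emph{Step 2. The Euler number is odd.} Consider the continuous section
\[
\beta(E,\Phi)=\int_\Sigma f_1\,\frac{2\Phi}{1+|\Phi|^2}.
\]
Let $\nu^\Phi:\Sigma\to\mathbb S^2$ be the map corresponding to $\Phi$. It is odd under $\tau$. Its second component is odd under $\rho$, hence orthogonal to $f_1$. So $\beta=0$ means that all three components are orthogonal to $f_1$. This holds for $\Phi=G$, since the components of $\nu$ lie in the kernel of $\cQ$.

Conversely, suppose $\beta(E,\Phi)=0$. Since
\[
\sum_i\cQ(\nu_i^\Phi)=8\pi(\deg\Phi-4)\le0,
\]
we have $\deg\Phi=4$, and the components of $\nu^\Phi$ lie in the kernel of $\cQ$. Comparison with the harmonic map equation gives $|\nabla\nu^\Phi|=|\nabla\nu|$. Hence $\nu^\Phi$ is a rotation of $\nu$. The rotation commutes with $\zeta\mapsto-\zeta$, so $\Phi=e^{i\alpha}G^{\pm1}$. Thus $\beta$ has exactly one zero on $\cT/\rho$.

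Near $(E_0,G)$ the maps $\nu^\Phi$ vary smoothly and determine $E$. A tangent vector in the kernel of $d\beta$ gives a section $\xi$ as in Lemma \ref{ros}. So $\xi$ is an infinitesimal rotation commuting with $\zeta\mapsto-\zeta$, and the vector is tangent to the fibre of $\cP$. The zero of $\beta$ is therefore transversal.

\emph{Step 3. The Euler number is even.} Let $o\in\Sigma$ be a fixed point of $\rho$, and use the same letter for its image in $\Sigma'$. The map $(E,\Phi)\mapsto\Phi(o)$ is equivariant and has modulus one. It is continuous except where $E=o+o'$ for some point $o'$. For such a divisor $o'-\rho o'\sim\eta$, so that $o'\ne\rho o'$ and $2o'\sim2\rho o'$. Hence $o'$ is a Weierstrass point, and there are only finitely many such divisors.

Choose a coordinate $\zeta$ centered at $o$ with $\zeta\circ\rho=\bar\zeta$. A divisor $E\in\cT$ near $o+o'$ has exactly one point near $o$. Let $\zeta_E$ be its coordinate. Near $o$, the function $\Phi$ equals $(\zeta-\zeta_E)/(\zeta-\bar\zeta_E)$ times a nonvanishing factor which is continuous on $\cP$. So $\Phi(o)$ equals $(\zeta_E/|\zeta_E|)^2$ times a continuous nonvanishing factor. Every singularity of this section therefore has even index. This contradicts Step 2.
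\end{proof}

\section{Proof of Theorem \ref{limit}}\label{last}

We first justify the notation $\mathcal R_t$. Up to similarity, Riemann's surfaces are parametrized by $\lambda>0$ as follows; see \cite{MP}. The squared radius $q$ of the circle at height $x_3$ satisfies $q'^2=4\Pi(q)$, where $\Pi=q(q-\lambda)(q+1/\lambda)$. The center of the circle moves in the $x_1$ direction with speed $q$. The translation group is generated by the vector joining two consecutive lines. Using $(\sqrt\Pi/q)'=(q+1/q)/(2\sqrt\Pi)$, we find that its vertical and horizontal components are $\int_\lambda^\infty\Pi^{-1/2}dq$ and $\int_\lambda^\infty q^{-1}\Pi^{-1/2}dq$. After the substitution $q=\lambda/s^2$, their ratio is
\[
t=\int_0^1\frac{s^2\,ds}{\sqrt{(1-s^2)(\lambda^2+s^2)}}\Big/\int_0^1\frac{\lambda\,ds}{\sqrt{(1-s^2)(\lambda^2+s^2)}} .
\]
The numerator decreases to $0$, and the denominator increases from $0$. So $\lambda\mapsto t$ is a bijection of $(0,\infty)$.

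We shall use the following known results. Let $\sigma_0=2\sqrt2/3$.

(A) Let $U_\varepsilon$ be bounded entire solutions of $\varepsilon^2\Delta U=W'(U)$ in $\R^3$, with $\varepsilon\to0$. Suppose that the measures $e_\varepsilon=\frac\varepsilon2|\nabla U_\varepsilon|^2+\frac1\varepsilon W(U_\varepsilon)$ and the Morse indices are locally bounded. Then along a subsequence
\[
e_\varepsilon\rightharpoonup\sigma_0m\,\mathcal H^2|_M,\qquad \varepsilon\nabla U_\varepsilon\otimes\nabla U_\varepsilon\rightharpoonup\sigma_0m\,\nu\otimes\nu\,\mathcal H^2|_M .
\]
Here $M$ is a smooth properly embedded minimal surface with unit normal $\nu$, and $m$ is a locally constant positive integer. Away from $M$, $U_\varepsilon\to\pm1$ locally uniformly, and the sign changes across $M$ where $m$ is odd \cite{HT,TW,Gu}. Where $m=1$, the nodal sets converge to $M$ in $C^1$ as single graphs \cite{Wang}.

(B) Let $\xi$ be a vector field with $\xi=f\nu$ and $\partial_\nu\xi=0$ on $M$. The second variation of the energy in the direction $\xi\cdot\nabla U_\varepsilon$ converges to $\sigma_0\int_Mm(|\nabla f|^2-|A|^2f^2)$, where $A$ is the second fundamental form \cite{Le,Ga}. This second variation is expressed through the two measures in (A). So the statement applies to periodic fields with compact support in a quotient by a translation.

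(C) A bounded solution of \eqref{AC} satisfies $1-|u|+|\nabla u|\le Ce^{-\dist(X,\{u=0\})/C}$, with an absolute constant $C$. A bounded solution which is positive in a half-space and vanishes on its boundary is one dimensional there \cite{BCN}.

(D) Two disjoint, connected, properly embedded minimal surfaces in $\R^3$ are parallel planes \cite{HM}. In the quotient of $\R^3$ by a translation, the ends of a properly embedded minimal surface of finite total curvature are all planar, all helicoidal, or all of Scherk type \cite{MR}. If such a surface is a torus with two planar ends, it is a quotient of one of Riemann's surfaces \cite{LRW}.

Now fix $t$, and let $v$ be the solution of Section \ref{pf1} with $T=th$. We keep the normalization of Proposition \ref{cyl}(a), and we translate in $z$ so that $v(0,0,0)=0$. The number $\delta$ and the constant in \eqref{bounds} are independent of $h$. Put $\varepsilon=1/h$, $U_\varepsilon(X)=u(hX)$ and $P_0=(t,0,1)$. Then $U_\varepsilon$ changes sign under the translation by $P_0$, and over one period
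\begin{equation}\label{Uy}
\int\varepsilon(\partial_yU_\varepsilon)^2\le C .
\end{equation}

\begin{lemma}\label{surface}
The hypotheses of (A) hold. Every limit $M$ is connected, is not flat, and has multiplicity one. Moreover
\begin{equation}\label{graph}
M\cap\{y<0\}=\{z+\Theta(x,y)\in\Z\},\qquad |\nabla\Theta|\le C\delta,\qquad \int_{y<0}|\nabla\Theta|^2<\infty .
\end{equation}
\end{lemma}

\begin{proof}
Use the Euclidean coordinates $(x,y,s)$. Let $E(y)$ and $K(y)$ be the integrals of $e^{-|x|}e_\varepsilon$ and $e^{-|x|}\varepsilon(\partial_yU_\varepsilon)^2$ over one period of the slice at height $y$. The identity
\[
\partial_y\big(e_\varepsilon-\varepsilon(\partial_yU_\varepsilon)^2\big)=\varepsilon\partial_x(\partial_xU_\varepsilon\,\partial_yU_\varepsilon)+\varepsilon\partial_s(\partial_sU_\varepsilon\,\partial_yU_\varepsilon)
\]
gives $|(E-K)'|\le E$. We have $E(0)\le C$, because $d\le\delta$ on $y=0$. We also have $\int K\le C$ by \eqref{Uy}. Gronwall's inequality then bounds the energy locally. The index is at most one in small balls. So (A) applies. By (A) and (C), $M$ is the local Hausdorff limit of the nodal sets.

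For $y\le0$ we have the decomposition \eqref{gauge} with $|\phi|\le C\delta$. Thus $v$ vanishes within a bounded distance of each point of $\{z+\theta\in h\Z\}$, and nowhere else. The functions $h^{-1}\theta(hx,hy)$ are $C\delta$-Lipschitz, and their Dirichlet integrals are bounded by \eqref{bounds}. This proves \eqref{graph}. The energy over each point of the half-plane is $e_0+O(\delta)$, and $e_0\to\sigma_0$. Since $\delta$ is small, $m=1$ on this part of $M$.

Suppose that $M$ is flat. By \eqref{graph}, $M=\{x_3\in\Z\}$, with multiplicity one. The nodal sets of $U_\varepsilon$ then converge in $C^1$ near the origin. By (C), the unscaled solutions $u$ converge locally to $\pm\tanh(x_3/\sqrt2)$ along a subsequence. For $|z|\le h/2$, the point with coordinates $(x,y,z)=(0,0,z)$ is at distance at least $|z|/2$ from $\{u=0\}$. The exponential estimate in (C) and dominated convergence now give $d(0,0)\to0$. This contradicts $d(0,0)=\delta$.

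So $M$ is not flat. By (D) it is connected, and hence $m\equiv1$.
\end{proof}

Let $\nu$ point into the region where $U_\varepsilon\to1$. Then $\nu(X+P_0)=-\nu(X)$. By (B), the form $\int|\nabla f|^2-|A|^2f^2$ has index at most one on the functions with $f(X+P_0)=-f(X)$. Passing to a subsequence, let $Y/h\to Y_\infty\in[0,\infty]$. The form is nonnegative on functions supported in $\{y<Y_\infty\}$.

\begin{lemma}\label{ends}
The surface $M/2P_0$ has finite total curvature and exactly two ends. They are planar and horizontal.
\end{lemma}

\begin{proof}
By the index bound, $M$ is stable in all small balls outside a compact subset of the quotient. Schoen's curvature estimate for stable surfaces \cite{Sch} shows that $|A|$ is bounded. By \eqref{Uy} and (A), $\int_{M/2P_0}\nu_2^2<\infty$. Testing the equation $\Delta\nu_2+|A|^2\nu_2=0$ with $\nu_2$ times a cutoff function, we get $\int|\nabla\nu_2|^2<\infty$. Since the Gauss map is conformal,
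\[
|A|^2=|A|^2\nu_2^2+2|\nabla\nu_2|^2 .
\]
So the total curvature is finite.

We apply (D). Scherk ends have linear area growth, which is excluded by \eqref{graph}. On a helicoidal end, $\nu$ differs from its limit by a rotating vector of size comparable to $1/r$, so that $\int\nu_2^2=\infty$. Hence the ends are planar. Each of them meets every distant circle parallel to $P_0$ exactly once. By \eqref{graph}, there are two ends, and they are horizontal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
Let $\Sigma$ be the conformal compactification of $M/2P_0$, and let $p$ be its genus. By Lemma \ref{ends} and the Gauss-Bonnet formula, $\nu$ extends to a holomorphic map of degree $p+1$. It is branched at the planar ends, so $p\ge1$. The translation by $P_0$ induces an antiholomorphic involution $\tau$ with $\nu\circ\tau=-\nu$. Since points have zero capacity, the index and stability properties of $M$ carry over to the form $\cQ$ on $\Sigma$.

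If $Y_\infty=\infty$, then $\cQ\ge0$, contrary to Proposition \ref{gauss}. Thus $Y_\infty$ is finite, and $\ind\cQ=1$. The reflection in the plane $y=Y_\infty$ induces an antiholomorphic involution $\rho$ of $\Sigma$ which commutes with $\tau$. It satisfies condition (a) of Proposition \ref{gauss}, because the solutions are even. It fixes the curves in which $M$ meets the plane. The map $\tau\rho$ changes $x_3$ by $1$ modulo $2$, so it has no fixed point on the surface and it exchanges the two ends. This is (b). Condition (c) follows from the stability in $\{y<Y_\infty\}$.

We conclude that $p=1$. By (D), $M$ is one of Riemann's surfaces. Its ends are horizontal and at distance one from each other, and it is invariant under $P_0=(t,0,1)$. Hence $M$ is a translate of $\mathcal R_t$. The convergence is in $C^1$ by (A). Every sequence $h\to\infty$ has a subsequence with such a limit. So the whole family converges to $\mathcal R_t$ after translations.
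\end{proof}

\end{document}
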